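\documentclass[journal,letterpaper,final,twocolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}

\begin{document}

\title{Polarization in comparator networks: Selection with an asymptotically minimum number of comparators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A $(t,n)$-selector is a comparator network that separates the $t$ smallest of $n$ items from the others. Its minimum size is of order $n\log t$, but the leading constant has been undetermined for large $t$. For the median, the best bounds known to us are $\frac12 n\log_2 n$ and about $1.893\,n\log_2 n$. A comparator acts on random bits as the polar transform acts on erasure channels, and we use this to construct, for every $t\le n/2$, a selector of depth $O(\log n)$ and size $n\log_2(t+1)+O(n\sqrt{\log(t+1)})$. This meets Alekseev's lower bound of 1969 whenever $t\to\infty$ and $t=o(n)$. For $t$ proportional to $n$, we prove a matching lower bound for all networks of depth $n^{o(1)}$. In particular, the minimum size of a median network of logarithmic depth is $(1+o(1))\,n\log_2 n$. For randomly ordered inputs and polynomially small error probability, the minimum size of a median network is shown to be $(1+o(1))\,n\log_2\log_2 n$, with no condition on depth.
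\end{abstract}

\section{Introduction and overview}

An algorithm that chooses its comparisons as it goes can find the median of $n$ items in linear time. A comparator network has to fix its comparisons in advance, and Alekseev showed that it then needs about $\frac12 n\log_2 n$ of them \cite{Alekseev}, \cite[Sect.~5.3.4]{Knuth}. The order of growth was later shown to be right, but the best constructions exceed this bound by a factor of almost four \cite{Pippenger}, \cite{JM}. We determine the leading constant by carrying Ar{\i}kan's channel polarization \cite{Arikan} over to comparator networks.

This section fixes the terminology, explains the connection, and states the results.

\subsection{Preliminaries}\label{sec:prelim}

A {\sl comparator} has two input wires and two output wires. It places the smaller input on its {\sl min} output and the larger on its {\sl max} output. A {\sl network} is an acyclic circuit of comparators in which no wire feeds more than one comparator. Its {\sl size} is the number of comparators, and its {\sl depth} is the largest number of comparators on a path. The {\sl mirror image} of a network is obtained by exchanging min and max everywhere.

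A network on $n$ wires is a {\sl $(t,n)$-selector} if a fixed set of $t$ outputs receives the $t$ smallest items, for every ordering of $n$ distinct input items. We call these the {\sl low} outputs and the others the {\sl high} outputs. By symmetry we take $1\le t\le n/2$. Let $U(t,n)$ be the minimum size of a $(t,n)$-selector, and $U(t,n;D)$ the minimum among those of depth at most $D$. Logarithms are to base 2. In this notation, Alekseev's bound is
\begin{align}\label{eq:alekseev}
U(t,n)\ge (n-t)\log(t+1).
\end{align}

The smallest item has {\sl rank} 1. {\sl Thresholding at $k$} replaces the items of rank at most $k$ by 0 and the others by 1. It commutes with every comparator, so networks can be analyzed on binary inputs. On such inputs every wire carries a nondecreasing Boolean function.

Three published results are used.

{\sl Sorting \cite{AKS}.} For every $n$ there is a sorting network on $n$ wires of depth $O(\log n)$, and hence of size $O(n\log n)$.

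{\sl Hoeffding's inequality \cite{Hoeffding}.} Let $X$ count the marked objects in several independent samples, each drawn with or without replacement, with $r$ draws in all. Then $P(X-EX\ge a)$ and $P(EX-X\ge a)$ are at most $e^{-2a^2/r}$ for $a\ge0$.

{\sl Harris's inequality \cite{Harris}.} Two decreasing events $A$, $A'$ on independent bits satisfy $P(A\cap A')\ge P(A)P(A')$.

\subsection{Comparator polarization}

Feed a comparator with two independent bits, each equal to 0 with probability $Z$. Its min and max outputs equal 0 with probabilities
\begin{align}\label{eq:step}
2Z-Z^2\quad\text{and}\quad Z^2,
\end{align}
respectively. These are the erasure probabilities of the two channels that one polar step makes from two erasure channels \cite[Prop.~6]{Arikan}. Repeating the step on identical copies gives a butterfly network in which almost every output is nearly certain to be 0 or nearly certain to be 1.

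This suggests how to select. We compare a wire only until its side of the threshold is settled, set it aside at that point, and sort the few wires that never settle.

Ar{\i}kan contrasts two rules for deciding which indices are reliable: the polar rule, based on $Z$, and the Reed--Muller (RM) rule, based on Hamming weight. Each has a role here. The polar rule gives the optimal size for random inputs. The RM rule, applied to many short butterflies joined by interleavers, gives the optimal size for worst-case inputs.

\subsection{Selection networks}

\subsubsection{Construction}
\begin{Theorem}\label{thm:upper}
There is an absolute constant $C$ such that, for all $1\le t\le n/2$, some $(t,n)$-selector has depth at most $C\log n$ and size at most
\begin{align*}
n\log(t+1)+Cn\sqrt{\log(t+1)}.
\end{align*}
It also delivers the item of rank $t$ to a fixed output.
\end{Theorem}

The proof is in Sect.~\ref{sec:upper}.

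\subsubsection{Converse}
The bound \eqref{eq:alekseev} charges only for the work done on behalf of the high outputs. In a shallow network the low outputs need an almost disjoint set of comparators.

\begin{Theorem}\label{thm:lower}
Every $(t,n)$-selector of depth at most $D$ has size at least
\begin{align*}
n\log\min\{t,\,n/D\}-n.
\end{align*}
\end{Theorem}

The proof is in Sect.~\ref{sec:lower}. The two theorems and \eqref{eq:alekseev} give the main result.

\begin{Corollary}\label{cor:main}
Let $t\to\infty$ with $t\le n/2$. If $t=o(n)$, then
\begin{align*}
U(t,n)=(1+o(1))\,n\log t.
\end{align*}
For all such $t$, including $t=n/2$, and any depth limit with $C\log n\le D\le n^{o(1)}$,
\begin{align*}
U(t,n;D)=(1+o(1))\,n\log t.
\end{align*}
\end{Corollary}

One case is not settled: $t$ proportional to $n$, with depth allowed to be a positive power of $n$. For the median with unlimited depth, we narrow the range of the constant from $[\frac12,1.893]$ to $[\frac12,1]$.

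\subsubsection{Random inputs}
For even $n$ and $c>0$, let $V_c(n)$ be the minimum size of a network that sends the $n/2$ smallest items to a fixed set of outputs with probability at least $1-n^{-c}$, when the input ordering is uniformly random.

\begin{Theorem}\label{thm:random}
For every fixed $c>0$,
\begin{align*}
|V_c(n)-n\log\log n|=O(n\log\log\log n).
\end{align*}
The upper bound is attained in depth $O(\log n)$. The lower bound holds at any depth.
\end{Theorem}

The proof is in Sect.~\ref{sec:random}.

\subsection{Relations to previous work}

Yao \cite{Yao} proved that $U(t,n)$ is asymptotic to $n\lceil\log(t+1)\rceil$ for fixed $t$. His recursive construction is a close relative of the pruned butterfly of Sect.~\ref{sec:recursive}, and we claim no novelty for Theorem~\ref{thm:upper} at small $t$. A single butterfly stops being useful near $t=\sqrt n$, and the content of the theorem lies beyond that point.

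For the median, Pippenger \cite{Pippenger} obtained size $(2+o(1))\,n\log n$. Jimbo and Maruoka \cite{JM} obtained size $C'n\log n+O(n)$ and depth $O(\log n)$ for every $C'>3/\log 3\approx1.893$. These are the closest earlier results. Both classify the items approximately and then use expander graphs to thin out the misplaced ones, and we keep that plan. Our gain comes from reducing the errors by a factor of about $2^\ell$ at a cost of only $\ell$ comparators per wire.

The potential behind Theorem~\ref{thm:lower} is Alekseev's. What we add is to apply it on both sides of the threshold and to bound the overlap. The approximate sorter of Lemma~\ref{lem:near} follows an idea from Chv\'atal's notes on sorting networks \cite{Chvatal}. Lemma~\ref{lem:inter} is a standard kind of estimate for random graphs.

The recursion \eqref{eq:step} appeared in the study of comparator networks before polar codes, in the butterfly tournament of Leighton and Plaxton \cite{LP}. Leighton, Ma, and Suel \cite{LMS} proved that median selection on random inputs needs size $\Theta(n\log\log n)$. Their result also covers constant success probability, which ours does not. Theorem~\ref{thm:random} supplies the leading constant. Pruning a polar transform to reach a log-logarithmic cost per symbol is due to Wang and Duursma \cite{WD}. The potential $\sqrt{Z(1-Z)}$ is familiar from work on the speed of polarization \cite{HAU}.

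\subsection{Paper outline}

Sect.~\ref{sec:recursive} defines the butterfly and its prunings. Sect.~\ref{sec:cascade} joins pruned butterflies into a network that removes any sufficiently sparse set of zeros. Sects.~\ref{sec:upper}, \ref{sec:lower}, and \ref{sec:random} prove the three theorems, and Sect.~\ref{sec:conclusion} lists what remains open. Two probabilistic lemmas are proved in the Appendix.

\section{Recursive comparator transformations}\label{sec:recursive}

\subsection{The butterfly}

The butterfly ${\cal B}_m$ has $2^m$ inputs, and its outputs are indexed by the binary strings of length $m$. The network ${\cal B}_0$ is a single wire, indexed by the empty string. To form ${\cal B}_{j+1}$, take two copies of ${\cal B}_j$ on disjoint inputs. For each $b\in\{0,1\}^j$, compare the two outputs indexed $b$, and give the min output the index $b0$ and the max output the index $b1$.

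After $j$ layers of ${\cal B}_m$, each index of length $j$ is thus carried by $2^{m-j}$ wires. Write $w_H(b)$ for the number of ones in $b$.

\begin{Proposition}\label{prop:butterfly}
(i) If the inputs are independent fair bits, a wire indexed $b$ equals 0 with probability $Z_b$, where $Z_\emptyset=\frac12$, $Z_{b0}=2Z_b-Z_b^2$, and $Z_{b1}=Z_b^2$.

(ii) On any binary input, a wire indexed $b$ can equal 0 only if at least $2^{w_H(b)}$ inputs are 0.
\end{Proposition}

\begin{IEEEproof}
The two wires entering a comparator depend on disjoint sets of inputs. This gives (i) by \eqref{eq:step}. A min output is 0 only if at least one of the two wires is 0, and a max output only if both are. Part (ii) follows by induction.
\end{IEEEproof}

The number $2^{w_H(b)}$ is also the weight of row $b$ of the polar generator matrix \cite[Prop.~17]{Arikan}.

\subsection{Pruning}

Let $B_1,B_2,\ldots$ be independent fair bits, and let $\tau\ge1$ be a stopping time for them. To {\sl prune} ${\cal B}_m$ by $\tau$, delete every comparator whose inputs have an index $b_1\cdots b_j$ on which $\tau\le j$. The wires with an index $b_1\cdots b_j$ on which $\tau=j$ become outputs and are called {\sl accepted}. The other outputs have indices of length $m$ on which $\tau>m$, and are called {\sl residual}. Pruning does not change the function carried by a surviving wire.

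\begin{Proposition}\label{prop:prune}
The pruned butterfly has size $2^{m-1}E[\min\{\tau,m\}]$ and has $2^mP(\tau>m)$ residual outputs.
\end{Proposition}

\begin{IEEEproof}
There are $2^jP(\tau>j)$ indices of length $j$ on which $\tau>j$. For $j<m$, each accounts for $2^{m-j-1}$ comparators, and summing over $j$ gives the size. Taking $j=m$ counts the residual outputs.
\end{IEEEproof}

To apply a pruned butterfly to an arbitrary number of wires, we split them into blocks of $2^m$ and use one copy on each block. The fewer than $2^m$ wires left over are declared residual. We call this a {\sl pass}.

\subsection{The RM rule}

For $1\le\ell\le m/2$, let ${\cal F}_{\ell,m}$ be ${\cal B}_m$ pruned by the first time $\tau$ at which $B_1+\cdots+B_\tau=\ell$.

\begin{Proposition}\label{prop:RM}
The network ${\cal F}_{\ell,m}$ has size at most $\ell\,2^m$. The fraction of its outputs that are residual is at most $\exp(-2(m/2-\ell)^2/m)$. If fewer than $2^\ell$ inputs are 0, then all accepted outputs are 1.
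\end{Proposition}

\begin{IEEEproof}
We have $E\tau=2\ell$, and $\tau>m$ means $B_1+\cdots+B_m<\ell$. The first two claims follow from Prop.~\ref{prop:prune} and Hoeffding's inequality. Every accepted index has weight $\ell$, so the last follows from Prop.~\ref{prop:butterfly}(ii).
\end{IEEEproof}

With $\ell=\lceil\log(t+1)\rceil$, this removes the $t$ smallest items from the accepted wires at essentially the cost in \eqref{eq:alekseev}. But a typical index has weight near $m/2$, and $2^m\le n$. When $t$ is much larger than $\sqrt n$, a single butterfly leaves almost all wires unsettled.

\section{Removing a sparse set of zeros}\label{sec:cascade}

We get past this obstacle by using several passes of short butterflies, with the accepted wires of each pass feeding the next. An input can defeat one block by placing $2^\ell$ zeros in it. If the interleavers between passes are well chosen, it takes nearly $2^\ell$ defeated blocks in one pass to defeat each block in the next.

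\subsection{The interleaver}

\begin{Lemma}\label{lem:inter}
Let $M\ge16$, and let $V$ wires be partitioned into nonempty groups of at most $M$ wires. They can be rearranged into $\lfloor V/M\rfloor$ blocks of $M$ wires and a remainder so that the following holds. For any set $S$ of groups and any set $T$ of blocks with
\begin{align*}
1\le|S|+|T|\le V/M^4,
\end{align*}
fewer than $3(|S|+|T|)$ wires run from $S$ to $T$.
\end{Lemma}

The proof is in the Appendix.

\subsection{The cascade}

\begin{Proposition}\label{prop:cascade}
Let $\ell\ge4$ and $z\ge2$ be integers, and put $M=2^{4\ell}$ and $J=\lceil(\log z)/(\ell-2)\rceil$. Suppose that
\begin{align}\label{eq:conditions}
z\le \frac{N}{2M^4},\qquad J\,(e^{-\ell/2}N+M)\le \frac N2.
\end{align}
Then there is a network on $N$ wires, of depth at most $4\ell J$ and size at most
\begin{align}\label{eq:cascadesize}
N\Big(\log z+\frac{4\log z}{\ell}+\ell\Big),
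\end{align}
with the following property. At most $J(e^{-\ell/2}N+M)$ of its outputs are designated residual, and on every binary input with at most $z$ zeros, all other outputs are 1.
\end{Proposition}

\begin{IEEEproof}
Use $J$ passes of ${\cal F}_{\ell,4\ell}$. The first acts on all $N$ wires. Pass $j+1$ acts on the accepted wires of pass $j$. These are grouped according to the block that produced them and rearranged by Lemma~\ref{lem:inter}. The residual wires of all passes are the residual outputs of the network.

By Prop.~\ref{prop:RM}, a pass has at most $\ell N$ comparators and at most $e^{-\ell/2}N+M$ residual wires. This gives the bounds on the depth and on the residual outputs. The size bound follows from
\begin{align*}
J\ell\le \frac{\ell}{\ell-2}\log z+\ell\le \log z+\frac{4\log z}{\ell}+\ell.
\end{align*}
By \eqref{eq:conditions}, at least $N/2$ wires enter each pass.

Now fix an input with at most $z$ zeros. Call a block {\sl overloaded} if it receives at least $2^\ell$ zeros, and let $S_j$ be the set of overloaded blocks in pass $j$. Comparators conserve the number of zeros, so $|S_j|\le z2^{-\ell}$ for every $j$. Hence $|S_j|+|S_{j+1}|\le z\le V/M^4$, where $V$ is the number of wires entering pass $j+1$.

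By Prop.~\ref{prop:RM}, every zero entering pass $j+1$ comes from a block in $S_j$. If $S_{j+1}$ is nonempty, Lemma~\ref{lem:inter} therefore gives
\begin{align*}
2^\ell|S_{j+1}|<3\big(|S_j|+|S_{j+1}|\big).
\end{align*}
Since $3/(2^\ell-3)\le 2^{2-\ell}$ for $\ell\ge4$, we have in all cases
\begin{align*}
|S_{j+1}|\le 2^{-(\ell-2)}|S_j|.
\end{align*}
Thus $|S_J|\le z\,2^{-\ell-(\ell-2)(J-1)}\le\frac14$. No block of the last pass is overloaded, so all its accepted outputs are 1.
\end{IEEEproof}

The argument counts overloaded blocks because one pass need not reduce the number of zeros appreciably. A block filled with zeros passes almost all of them on.

\section{Selection for all inputs}\label{sec:upper}

\subsection{Approximate sorting}

The cascade needs the zeros to be sparse. The next lemma arranges this at a lower-order cost.

\begin{Lemma}\label{lem:near}
Let $0<\epsilon\le1/32$ and $n\ge\epsilon^{-5}$. There is a network on $n$ wires of depth $O(\log(1/\epsilon))$, with ordered outputs, such that for every $k$ and every binary input with $k$ zeros, at most $\epsilon n$ zeros lie outside the first $k$ outputs.
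\end{Lemma}

The proof is in the Appendix. The number of ones among the first $k$ outputs equals the number of zeros outside them, so it obeys the same bound.

\subsection{Proof of Theorem~\ref{thm:upper}}

We may assume that $n$ exceeds a large absolute constant, since otherwise a sorting network suffices.

It is enough to divide the wires into three fixed sets $H$, $L$, and $R$, such that on every input the items on $H$ have rank greater than $t$ and those on $L$ have rank less than $t$. We then sort $R$. The low outputs are $L$ together with the first $t-|L|$ outputs of the sorter, and the last of these carries the item of rank $t$. In both cases below $|R|=o(n/\log n)$, so this final step has size $o(n)$ and depth $O(\log n)$.

{\sl Case 1: $t\le n^{1/4}$.} Put $\ell=\lceil\log(t+1)\rceil$ and $m=\lfloor\frac34\log n\rfloor$, so that $\ell\le0.4m$. Apply one pass of ${\cal F}_{\ell,m}$. Let $H$ be the accepted wires, $R$ the residual wires, and $L$ empty. Thresholding at $t$ produces fewer than $2^\ell$ zeros, so $H$ has the required property by Prop.~\ref{prop:RM}. The same proposition gives size at most $n\ell$ and
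\begin{align*}
|R|\le ne^{-m/50}+2^m=n^{1-\Omega(1)}.
\end{align*}

{\sl Case 2: $t>n^{1/4}$.} Put
\begin{gather*}
\ell=\lceil\sqrt{\log n}\,\rceil,\quad M=2^{4\ell},\quad \epsilon=M^{-6},\\
z=\min\{t,\lfloor\epsilon n\rfloor\}.
\end{gather*}
Then $M=n^{o(1)}$, and the number of passes in Prop.~\ref{prop:cascade} is $J=O(\ell)$. Both conditions in \eqref{eq:conditions} hold for every $N\ge n/M$. The first holds because $z\le n/M^6\le N/M^5$. The second holds because $Je^{-\ell/2}$ and $JM^2/n$ tend to zero.

Begin with the network of Lemma~\ref{lem:near}, which has depth $O(\ell)$ and size $O(n\ell)$.

Its last $n-t$ outputs contain at most $z$ items of rank at most $t$, as we see by thresholding at $t$. Apply the cascade of Prop.~\ref{prop:cascade} to these wires, and let $H$ consist of its nonresidual outputs.

Its first $t-1$ outputs contain at most $z$ items of rank at least $t$, as we see by thresholding at $t-1$. If $t-1\ge n/M$, apply the mirror image of the cascade to these wires, and let $L$ consist of its nonresidual outputs. Otherwise let $L$ be empty.

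The sets $H$ and $L$ have the required properties, and the remaining wires form $R$. We have
\begin{align*}
|R|\le 1+\frac nM+2J(e^{-\ell/2}n+M)=n\,2^{-\Omega(\sqrt{\log n})}.
\end{align*}
The cascades act on disjoint sets of wires. By \eqref{eq:cascadesize}, their total size is at most $n\log t+O(n\sqrt{\log n})$, and their depth is $O(\ell^2)=O(\log n)$. Since $\log n<4\log t$, the theorem follows. \hfill\IEEEQED

\section{A two-sided lower bound}\label{sec:lower}

\subsection{Comparators that see equal bits}

For a binary input $x$, let $N_{11}(x)$ be the number of comparators that receive two ones, and $N_{00}(x)$ the number that receive two zeros.

\begin{Proposition}\label{prop:onesided}
Consider a $(t,n)$-selector and an integer $0\le u\le t$. If $x$ has $t-u$ zeros and $x'$ has $t+u$ zeros, then
\begin{align*}
N_{11}(x)&\ge(n-t)\log(u+1),\\
N_{00}(x')&\ge t\log(u+1).
\end{align*}
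\end{Proposition}

\begin{IEEEproof}
For a wire $w$ that carries 1 on input $x$, let $s(w)\ge1$ be the least number of ones of $x$ that must be changed to zeros to make $w$ carry 0. Process the comparators one at a time in a topological order. Let $\Phi$ be the sum of $\log s(w)$ over the current wires that carry 1. Initially $\Phi=0$.

A comparator that receives two zeros does not affect $\Phi$. Suppose it receives a one and a zero. The zero remains a zero when further inputs are changed to zero, so the max output has the same value of $s$ as the input carrying 1. Again $\Phi$ is unchanged.

Suppose it receives two ones, with values $s\le s'$. The min output has value $s$. The max output has value at most $s+s'\le2s'$, because making both sets of changes forces both inputs to 0. So $\Phi$ increases by at most 1.

At the end, therefore, $\Phi\le N_{11}(x)$. Each high output carries 1 on every input with at most $t$ zeros, so it has $s\ge u+1$. This proves the first inequality. The second is its mirror image, applied to the $t$ low outputs.
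\end{IEEEproof}

The choice $u=t$ in the first inequality recovers \eqref{eq:alekseev}.

\subsection{Proof of Theorem~\ref{thm:lower}}

Fix any ordering of the input items. Obtain $x$ by thresholding it at $t-u$, and $x'$ by thresholding it at $t+u$. A comparator counted in both $N_{11}(x)$ and $N_{00}(x')$ receives two items with ranks in $(t-u,t+u]$. There are $2u$ such items, and each passes through at most $D$ comparators. Hence at most $uD$ comparators are counted twice. By Prop.~\ref{prop:onesided}, the size is at least
\begin{align*}
N_{11}(x)+N_{00}(x')-uD\ge n\log(u+1)-uD.
\end{align*}
Take $u=\min\{t,\lfloor n/D\rfloor\}$. Then $uD\le n$ and $u+1\ge\min\{t,n/D\}$, which gives the theorem. \hfill\IEEEQED

If $D\le n^{o(1)}$, then $\log\min\{t,n/D\}=(1-o(1))\log t$. This completes the proof of Corollary~\ref{cor:main} as well.

\section{Selection for random inputs}\label{sec:random}

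Constants in this section may depend on $c$, and $n$ is assumed to be large.

\subsection{Speed of polarization}

Follow a random path through the butterfly by putting $Z_j=Z_{B_1\cdots B_j}$, and define
\begin{align*}
L_j=\log\frac1{\min\{Z_j,1-Z_j\}}.
\end{align*}
Thus $L_0=1$, and a wire with a large $L_j$ is almost constant.

\begin{Proposition}\label{prop:speed}
Given the past, one of the two equally likely steps gives $L_{j+1}=2L_j$, and the other gives
\begin{align*}
\max\{L_j-1,1\}\le L_{j+1}\le2L_j.
\end{align*}
Moreover, $P(L_j\le j/5)\le2^{-j/10}$.
\end{Proposition}

\begin{IEEEproof}
Let $Y=\min\{Z_j,1-Z_j\}$. The two possible next values of this minimum are $Y^2$ and $\min\{2Y-Y^2,(1-Y)^2\}$. The latter lies between $Y^2$ and $\min\{2Y,\frac12\}$, which proves the first claim.

Put $g(Z)=\sqrt{Z(1-Z)}$. By the Cauchy--Schwarz inequality,
\begin{multline*}
\frac{g(Z^2)+g(2Z-Z^2)}{g(Z)}\\
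=\sqrt{Z(1+Z)}+\sqrt{(1-Z)(2-Z)}\le\sqrt3.
\end{multline*}
Hence $E\,g(Z_j)\le\frac12(\sqrt3/2)^j\le\frac12\,2^{-j/5}$. If $L_j\le j/5$, then $g(Z_j)\ge2^{-1/2-j/10}$. Markov's inequality gives the second claim.
\end{IEEEproof}

\subsection{Proof of the upper bound in Theorem~\ref{thm:random}}

Put
\begin{align*}
\lambda=(c+2)\log n+1,\quad k=\lceil16\log\log n\rceil,\quad m=11k.
\end{align*}
Let $\tau$ be the first $j$ with $L_j\ge\lambda$; this is the polar rule. Apply one pass of ${\cal B}_m$ pruned by $\tau$, and sort the residual wires.

{\sl Size of the pass.} By Prop.~\ref{prop:speed}, a step that does not double $L_j$ changes $\log L_j$ by at least $-2/L_j$. Therefore
\begin{align*}
E[\log L_{j+1}-\log L_j\mid B_1,\ldots,B_j]\ge\frac12-\frac1{L_j}.
\end{align*}
Sum this up to time $\tau'=\min\{\tau,m\}$, and use $L_{\tau'}\le2\lambda$, to obtain
\begin{align*}
\frac12E\tau'\le\log(2\lambda)+\sum_{j<m}E\frac1{L_j}.
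\end{align*}
For $j\ge1$ we have $E[1/L_j]\le2^{-j/10}+5/j$, so the sum is $O(\log m)$. By Prop.~\ref{prop:prune}, the pass has size at most
\begin{align*}
n\log\log n+O(n\log\log\log n).
\end{align*}

{\sl Size of the sorter.} With probability at least $1-2^{-k}$ we have $L_{10k}>2k$. In that event $L_j$ stays above $k$ during the next $k$ steps, so each of them multiplies it by at least $1-1/k$. By Hoeffding's inequality, at least $k/4$ of these steps are doublings, except with probability $e^{-k/8}$. When both events occur,
\begin{align*}
L_m\ge2k\,(1-1/k)^k\,2^{k/4}\ge2^{k/4}\ge\lambda.
\end{align*}
Thus $P(\tau>m)\le2/\log^2n$. There are $O(n/\log^2n)$ residual wires, and sorting them takes size $o(n)$ and depth $O(\log n)$.

{\sl Error probability.} Place an accepted wire with index $b$ in $H$ if $Z_b<\frac12$, and in $L$ otherwise. On independent fair bits, the probability that some wire in $H$ carries 0 or some wire in $L$ carries 1 is at most $n2^{-\lambda}$.

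A random ordering thresholded at $n/2$ is distributed as independent fair bits conditioned on having $n/2$ zeros. This condition has probability at least $1/(n+1)$. So all accepted wires are on the correct side of the median, except with probability at most $n(n+1)2^{-\lambda}\le n^{-c}$.

In particular $|L|,|H|\le n/2$. We take the low outputs to be $L$ and the first $n/2-|L|$ outputs of the sorter. \hfill\IEEEQED

\subsection{Proof of the lower bound in Theorem~\ref{thm:random}}

Consider any network with error probability at most $n^{-c}$. Let $p_w\in(0,1)$ be the probability that wire $w$ carries 0 when the inputs are independent fair bits. Put $\kappa=\log\log n$ and
\begin{align*}
\phi(p)=\log\max\{\log(1/p),\,\kappa\}.
\end{align*}
The function $\phi$ is nonnegative and nonincreasing. We follow the potential
\begin{align*}
\Psi=\sum_w\big[\phi(p_w)+\phi(1-p_w)\big],
\end{align*}
summed over the current wires. Initially $\Psi=2n\log\kappa$.

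{\sl One comparator.} Let its inputs have probabilities $p\le p'$. The min output is 0 with probability at least $p'$. By Harris's inequality, the max output is 0 with probability at least $pp'$. The terms $\phi(p_w)$ therefore increase in total by at most
\begin{align*}
\phi(pp')-\phi(p)\le\min\Big\{1,\ \log\Big(1+\frac{\log(1/p')}{\kappa}\Big)\Big\}.
\end{align*}
By the mirror argument, the terms $\phi(1-p_w)$ increase in total by at most the same expression with $1-p$ in place of $p'$. Since $p\le p'$, at least one of $p'$ and $1-p$ is at least $\frac12$. Hence $\Psi$ increases by at most $1+\log(1+1/\kappa)\le1+2/\kappa$.

{\sl The outputs.} Independent fair bits can be generated by thresholding a random ordering at an independent binomial variable $K$ with parameters $n$ and $\frac12$. When the network succeeds on the ordering, exactly $(K-n/2)^+$ high outputs carry 0. With $\gamma=\frac12\min\{c,\frac12\}$, it follows that
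\begin{align*}
\sum_{w\ \rm high}p_w\le\frac{\sqrt n}2+\frac{n^{1-c}}2\le n^{1-2\gamma}.
\end{align*}
So all but $n^{1-\gamma}$ high outputs have $p_w\le n^{-\gamma}$. Likewise, all but $n^{1-\gamma}$ low outputs have $1-p_w\le n^{-\gamma}$. The final potential is therefore at least
\begin{align*}
(n-2n^{1-\gamma})\log(\gamma\log n)=n\log\log n-O(n).
\end{align*}
The size of the network is at least
\begin{align*}
\frac{n\log\log n-O(n)-2n\log\kappa}{1+2/\kappa},
\end{align*}
which is $n\log\log n-O(n\log\log\log n)$. \hfill\IEEEQED

\section{Concluding remarks}\label{sec:conclusion}

\subsection{Deep networks}

By Theorem~\ref{thm:lower}, a median network of size at most $(1-\theta)\,n\log n$ must have depth $\Omega(n^\theta)$. Its proof shows more. Such a network would have to spend a constant fraction of its comparators on pairs of items close to the median, on every input. We conjecture that this does not help, and that $U(n/2,n)=(1+o(1))\,n\log n$ with no condition on depth. We have not been able to prove it.

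\subsection{Lower-order terms}

For the median at depth $C\log n$, our bounds place the minimum size between $n\log n-O(n\log\log n)$ and $n\log n+O(n\sqrt{\log n})$. The second error term balances two costs. Each pass loses two bits out of $\ell$, and the approximate sorter uses $O(\ell)$ comparators per wire. The true second-order term is unknown. The constants hidden in the lower-order terms come partly from \cite{AKS} and are large, so the results are asymptotic in nature.

\subsection{Explicit constructions}

The network of Theorem~\ref{thm:random} is explicit. That of Theorem~\ref{thm:upper} uses permutations whose existence is shown by a random choice, and the estimates in the Appendix show that in Case 2 this choice succeeds with probability $1-o(1)$. An explicit family with the property in Lemma~\ref{lem:inter} would make the cascade explicit. For the leading term it would be enough to have $M^{o(1)}$ in place of the constant 3.

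\appendix

\subsection{Proof of Lemma~\ref{lem:inter}}

Assign the $V$ wires to the $V$ positions by a uniformly random bijection. Fix $S$ and $T$ with $|S|+|T|=s\le V/M^4$. At most $sM$ wires leave $S$, and $T$ has at most $sM$ positions. Any $3s$ given wires all land in $T$ with probability at most $(sM/V)^{3s}$. The probability that $3s$ or more wires run from $S$ to $T$ is thus at most
\begin{align*}
\binom{sM}{3s}\Big(\frac{sM}V\Big)^{3s}\le\Big(\frac{sM^2}{V}\Big)^{3s}.
\end{align*}
There are at most $2V$ groups and blocks together, so there are at most $(2eV/s)^s$ pairs $(S,T)$ with $|S|+|T|=s$. The probability that the conclusion fails is at most
\begin{align*}
\sum_{1\le s\le V/M^4}\Big(\frac{2e\,s^2M^6}{V^2}\Big)^s\le\sum_{s\ge1}\Big(\frac{2e}{M^2}\Big)^s<1.
\end{align*}
Some bijection therefore has the stated property. \hfill\IEEEQED

\subsection{Proof of Lemma~\ref{lem:near}}

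Put $q=\lceil\epsilon^{-3}\rceil$ and $N=\lfloor n/q\rfloor$. Set aside $n-Nq<q$ wires. Split the others into $N$ blocks of $q$ wires, and sort each block.

Choose independent uniformly random permutations $\pi_1,\ldots,\pi_q$ of $\{1,\ldots,N\}$. Form $N$ new blocks, where new block $b$ takes the $j$th smallest output of old block $\pi_j(b)$ for each $j$. Sort each new block. The depth is $O(\log q)=O(\log(1/\epsilon))$.

Order the outputs as follows: first the smallest output of every new block, then the second smallest of every new block, and so on. The wires set aside come last.

Let $z_a$ be the number of zeros in old block $a$, and let $\mu=\frac1N\sum_az_a$. New block $b$ receives
\begin{align*}
c_b=\sum_{j=1}^q1\{z_{\pi_j(b)}\ge j\}
\end{align*}
zeros, and $Ec_b=\mu$. Fix $(z_a)$ and a set $T$ of new blocks. The sum $\sum_{b\in T}c_b$ counts marked objects in $q$ independent samples without replacement, with at most $Nq$ draws in all. Hoeffding's inequality gives
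\begin{align*}
P\Big(\sum_{b\in T}(c_b-\mu)\ge\frac{\epsilon Nq}2\Big)\le e^{-\epsilon^2qN/2}.
\end{align*}
There are at most $(2q+2)^N$ choices of $(z_a)$ and $T$. For $\epsilon\le1/32$,
\begin{align*}
\frac{\epsilon^2q}{2}\ge\frac1{2\epsilon}>\ln(2q+2).
\end{align*}
So the permutations can be fixed in such a way that none of these events occurs. Taking $T=\{b:c_b>\mu\}$, we then have $\sum_b(c_b-\mu)^+\le\epsilon n/2$ for every input.

If the input has $k$ zeros, then $\lfloor\mu\rfloor N\le k$. The first $k$ outputs thus include the lowest $\lfloor\mu\rfloor$ positions of every new block. The number of zeros outside them is at most
\begin{align*}
\sum_b(c_b-\lfloor\mu\rfloor)^++q\le\frac{\epsilon n}2+N+q\le\epsilon n,
\end{align*}
since $N\le\epsilon^3n\le\epsilon n/4$ and $q\le\epsilon n/4$. \hfill\IEEEQED

\begin{thebibliography}{99}

\bibitem{Alekseev}
V.~E. Alekseev, ``Sorting algorithms with minimum memory,'' {\em Kibernetika}, vol.~5, no.~5, pp.~99--103, 1969.

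\bibitem{Knuth}
D.~E. Knuth, {\em The Art of Computer Programming, Vol.~3: Sorting and Searching}, 2nd ed. Addison-Wesley, 1998.

\bibitem{Pippenger}
N.~Pippenger, ``Selection networks,'' {\em SIAM J. Comput.}, vol.~20, pp.~878--887, 1991.

\bibitem{JM}
S.~Jimbo and A.~Maruoka, ``A method of constructing selection networks with $O(\log n)$ depth,'' {\em SIAM J. Comput.}, vol.~25, pp.~709--739, 1996.

\bibitem{Arikan}
E.~Ar{\i}kan, ``Channel polarization: A method for constructing capacity-achieving codes for symmetric binary-input memoryless channels,'' {\em IEEE Trans. Inf. Theory}, vol.~55, pp.~3051--3073, 2009. arXiv:0807.3917.

\bibitem{AKS}
M.~Ajtai, J.~Koml\'os, and E.~Szemer\'edi, ``Sorting in $c\log n$ parallel steps,'' {\em Combinatorica}, vol.~3, pp.~1--19, 1983.

\bibitem{Hoeffding}
W.~Hoeffding, ``Probability inequalities for sums of bounded random variables,'' {\em J. Amer. Statist. Assoc.}, vol.~58, pp.~13--30, 1963.

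\bibitem{Harris}
T.~E. Harris, ``A lower bound for the critical probability in a certain percolation process,'' {\em Proc. Cambridge Philos. Soc.}, vol.~56, pp.~13--20, 1960.

\bibitem{Yao}
A.~C. Yao, ``Bounds on selection networks,'' {\em SIAM J. Comput.}, vol.~9, pp.~566--582, 1980.

\bibitem{Chvatal}
V.~Chv\'atal, ``Lecture notes on the new AKS sorting network,'' Rutgers University, Tech. Rep. DCS-TR-294, 1992.

\bibitem{LP}
T.~Leighton and C.~G. Plaxton, ``Hypercubic sorting networks,'' {\em SIAM J. Comput.}, vol.~27, pp.~1--47, 1998.

\bibitem{LMS}
T.~Leighton, Y.~Ma, and T.~Suel, ``On probabilistic networks for selection, merging, and sorting,'' {\em Theory Comput. Syst.}, vol.~30, pp.~559--582, 1997.

\bibitem{WD}
H.-P. Wang and I.~M. Duursma, ``Log-logarithmic time pruned polar coding,'' {\em IEEE Trans. Inf. Theory}, vol.~67, pp.~1509--1521, 2021.

\bibitem{HAU}
S.~H. Hassani, K.~Alishahi, and R.~L. Urbanke, ``Finite-length scaling for polar codes,'' {\em IEEE Trans. Inf. Theory}, vol.~60, pp.~5875--5898, 2014.

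\end{thebibliography}

\end{document}
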